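\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\numberwithin{equation}{section}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem*{definition}{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\dpr}{^{\prime\prime}}

\begin{document}

\title[Fundamental groups of strongly solid factors]{Strongly solid ${\rm II_1}$ factors with prescribed fundamental group}
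\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every Borel probability measure $\kappa$ on $\R$ we associate a nonamenable strongly solid ${\rm II_1}$ factor $M_\kappa$ with the Haagerup property and the complete metric approximation property. We show that $M_\kappa$ retains the measure class of $\kappa$ and that amplifying $M_\kappa$ amounts to translating $\kappa$. It follows that every countable subgroup of $\R_+^*$, as well as uncountable subgroups of any Hausdorff dimension in $(0,1)$, is the fundamental group of such a factor. The proof establishes the uniqueness, up to unitary conjugacy, of a singular maximal abelian subalgebra, in the absence of relative property (T) and of commuting nonamenable subalgebras.
\end{abstract}

\maketitle

\section{Introduction and statement of the Main Theorem}

The fundamental group $\mathcal F(M)$ of a ${\rm II_1}$ factor $M$, introduced by Murray--von Neumann \cite{MvN43}, consists of all $\lambda>0$ for which the amplification $M^\lambda$ is isomorphic to $M$. Connes \cite{Co80} proved that it is countable for the factors of icc property (T) groups. The first computations with a result other than $\R_+^*$ are due to Popa, who realized the trivial group in \cite{Po01} and every countable subgroup of $\R_+^*$ in \cite{Po03}. Constructions based on free products were then given by Ioana--Peterson--Popa \cite{IPP05} and Houdayer \cite{Ho07}. In \cite{PV08a}, Popa--Vaes found factors with separable predual whose fundamental group is uncountable and different from $\R_+^*$. All these constructions rely on a diffuse subalgebra with some form of relative property (T).

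The free group factors lie at the opposite end of the theory. They have the Haagerup property and the complete metric approximation property (CMAP) \cite{Ha78, DCH85}. Ozawa--Popa \cite{OP07} showed that they are {\em strongly solid}, meaning that the normalizer of any diffuse amenable subalgebra generates an amenable von Neumann algebra. Their fundamental group is $\R_+^*$: this is due to R\u{a}dulescu \cite{Ra91} for $\rL(\F_\infty)$, and it follows for all ranks from the recent isomorphism theorem of OpenAI \cite{OA26a} (see also \cite{Sh26}). Houdayer--Shlyakhtenko \cite{HS09} constructed nonamenable factors that share these three properties and are not free group factors. This raises the question of which groups occur as fundamental groups of such factors. The two usual sources of rigidity are missing here, since the Haagerup property excludes diffuse subalgebras with relative property (T) and strong solidity excludes commuting nonamenable subfactors.

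In this paper, we show that all the following groups occur.

\begin{definition}
Let $\kappa$ be any Borel probability measure on $\R$. Its {\em quasi-invariance group} is $H_\kappa := \{t \in \R : \kappa \ast \delta_t \sim \kappa\}$, where $\sim$ stands for mutual absolute continuity.
\end{definition}

Every countable subgroup $H < \R$ is of this form: take $\kappa$ purely atomic with set of atoms $H$. So is the invariance group of any ergodic measure in the sense of Aaronson--Nadkarni \cite{AN87}, because each translate of such a measure is either equal or singular to it. These are the groups used in \cite{PV08a}, and their Hausdorff dimension can be any number in $(0,1)$.

\begin{maintheorem}
To every Borel probability measure $\kappa$ on $\R$ one can associate a nonamenable ${\rm II_1}$ factor $M_\kappa$ with separable predual in such a way that the following assertions hold.
\begin{enumerate}
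\item The factor $M_\kappa$ is strongly solid and has the Haagerup property and the CMAP.
\item For all $\kappa, \kappa'$ and all $t \in \R$, we have $M_{\kappa'} \cong (M_\kappa)^{\exp(t)}$ if and only if $\kappa' \sim \kappa \ast \delta_t$. In particular, $\mathcal F(M_\kappa) = \exp(H_\kappa)$.
\end{enumerate}
\end{maintheorem}

We know of no published example of a strongly solid factor with an uncountable fundamental group other than $\R_+^*$. For factors with all three properties of item (1), we know of no published computation with any result other than $\R_+^*$. Without the approximation properties, countable groups can be approached in another way. The preprint \cite{OA26b} describes the finite index bimodules of the factors of property (T) lattices, some of which are strongly solid by \cite{CS11}, and one may then form free products as in \cite{IPP05, HU15}. The Main Theorem does not characterize the fundamental groups of strongly solid factors (see Remark \ref{rem-open}).

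Let us describe the proof. The factor $M_\kappa$ is a finite corner of an $A$-valued semicircular system $\cM_\kappa$ in the sense of Shlyakhtenko \cite{Sh97}, where $A = \rL^\infty(\R \times \{\pm1\}^\N)$. The covariance is a kernel that applies independent noise to the coordinates in $\{\pm1\}^\N$. The noise is strong enough that no diffuse subalgebra of $A$ has intertwiners outside $A$. Combined with Vaes's theorem on normalizers \cite{Va13}, in the semifinite form due to Houdayer--Ueda \cite{HU15}, this gives strong solidity. On the other hand, the noise leaves a correlation $1/2$ on every coordinate. As a result, the sequence of coordinate functions violates Ozawa's condition (AO) \cite{Oz03}, whereas condition (AO) does hold relative to $A$ (Theorem \ref{thm-AO}). We deduce that every isomorphism $\cM_{\kappa'} \to \cM_\kappa$ preserves $A$ up to unitary conjugacy. The kernel is designed so that the resulting transformation of $\R \times \{\pm 1\}^\N$ must be a translation in the first variable that matches $\kappa'$ with $\kappa$.

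Several ingredients come from earlier work. Strong solidity of semicircular systems associated with {\em mixing} bimodules is studied in \cite{HS09} and by Krogager--Vaes \cite{KV16}. Houdayer--Shlyakhtenko--Vaes \cite{HSV16} classify a family of free Araki--Woods factors by locating an abelian subalgebra of the continuous core and reading off a measure class. The averaging over infinitely many variables that we use to contradict condition (AO) appears for $q$-Gaussian algebras in the work of Borst--Caspers--Klisse--Wasilewski \cite{BCKW21} and Caspers \cite{Ca22}.

In Section \ref{further}, we show that $M_\kappa$ does not embed into a free group factor and that each group $\exp(H_\kappa)$ is realized by a continuum of factors.

\tableofcontents

\section{Preliminaries}

All von Neumann algebras have separable predual. We write $\N = \{1, 2, \dots\}$, we denote by $\odot$ the algebraic tensor product and we fix a nonprincipal ultrafilter $\omega$ on $\N$. The word {\em min-continuous} refers to the minimal tensor norm.

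\subsection*{Popa's intertwining techniques}

Let $(\cM, \Tr)$ be any semifinite von Neumann algebra and $B \subset \cM$ any von Neumann subalgebra with trace preserving conditional expectation $\rE_B$. Let $e \in \cM$ be any nonzero finite trace projection and $Q \subset e \cM e$ any von Neumann subalgebra. By \cite{Po01, Po03} and \cite[Theorem 4.3]{HI15}, the following conditions are equivalent. When they hold, we write $Q \preceq_{\cM} B$.
\begin{itemize}
\item[(a)] There exist $n \geq 1$, a finite trace projection $f \in \bM_n(B)$, a unital normal $\ast$-homomorphism $\psi : Q \to f \bM_n(B) f$ and a nonzero partial isometry $v \in \bM_{1,n}(e\cM)f$ with $av = v\psi(a)$ for all $a \in Q$.
\item[(b)] Some corner $e_0Qe_0$, where $e_0 \in Q$, satisfies (a) with $n = 1$.
\item[(c)] No net $(w_j)_j$ in $\mathcal U(Q)$ satisfies $\rE_B(a^* w_j b) \to 0$ strongly for all $a, b \in e\cM$.
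\end{itemize}

\subsection*{Amalgamated free products}

Let $\tM = \cM_1 \ast_A \cM_2$ be any amalgamated free product of semifinite von Neumann algebras with respect to trace preserving conditional expectations. The next lemma is a case of \cite[Theorem 1.1]{IPP05}, stated for semifinite algebras.

\begin{lem}\label{lem-IPP}
Let $e \in \cM_1$ be any nonzero finite trace projection and $Q \subset e \cM_1 e$ any von Neumann subalgebra with $Q \npreceq_{\cM_1} A$. Then $Q' \cap e \tM e \subset \cM_1$ and $Q \npreceq_{\tM} \cM_2$. In particular, $Q \npreceq_{\tM} A$.
\end{lem}

\begin{proof}
Take a net $(w_j)_j$ in $\mathcal U(Q)$ with $\rE_A(a^*w_jb) \to 0$ strongly for all $a, b \in e\cM_1$. For any $A$-$Q$-bimodule $\mathcal L$ and all $\eta, \eta' \in \mathcal L$, we have
$$|\langle w_j (b \otimes_A \eta) w_j^*, a \otimes_A \eta' \rangle| \leq \|\rE_A(a^*w_jb)\eta\| \, \|\eta'\| \to 0.$$
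So $e\rL^2(\cM_1) \otimes_A \mathcal L$ has no nonzero $Q$-central vector. By the decomposition into reduced words, both the $\cM_1$-$\cM_1$-bimodule $\rL^2(\tM) \ominus \rL^2(\cM_1)$ and the $\cM_1$-$\cM_2$-bimodule $\rL^2(\tM)$ are of the form $\rL^2(\cM_1) \otimes_A \mathcal L$. The first gives the assertion on the relative commutant. The second excludes an intertwiner $v$ as in (a), since $v$ is a $Q$-central vector when $Q$ acts on the right through $\psi$.
\end{proof}

The following theorem is due to Vaes \cite{Va13} in the tracial case, where it improves on a result of Ioana \cite{Io12}. The semifinite statement is \cite[Theorem A.4]{HU15} together with the paragraph following it.

\begin{thm}\label{thm-Vaes}
Assume that $A$ is amenable. Let $e \in \tM$ be any nonzero projection dominated by a finite trace projection of $A$. Let $D \subset e \tM e$ be any amenable von Neumann subalgebra such that $N := \mathcal N_{e \tM e}(D)\dpr$ is not amenable. Then $D \preceq_{\tM} A$ or $N \preceq_{\tM} \cM_1$ or $N \preceq_{\tM} \cM_2$.
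\end{thm}

\subsection*{Semicircular systems over a measure space}

We recall the construction of \cite{Sh97} (see also \cite{KV16}) in a concrete form. Let $(X, m)$ be any standard $\sigma$-finite measure space and put $A = \rL^\infty(X, m)$. A {\em symmetric kernel} is a Borel family $\nu(x, \cdot)$ of finite measures on $X$ such that the measure $m(\mathrm d x)\nu(x, \mathrm d x')$ on $X^2$, also denoted by $\nu$, is invariant under the flip. For $k \geq 0$, define the path measure on $X^{k+1}$ by
$$\nu_k := m(\mathrm dx_0)\, \nu(x_0, \mathrm dx_1) \cdots \nu(x_{k-1}, \mathrm dx_k).$$
We denote by $\nu^{(k)}$ the measure class on $X^2$ that is the image of the class of $\nu_k$ under the map $(x_0, \dots, x_k) \mapsto (x_0, x_k)$.

Let $\mathcal E$ be any separable real Hilbert space, with complexification $\mathcal E_\C$. Put
$$\cH := \bigoplus_{k \geq 0} \rL^2(X^{k+1}, \nu_k ; \mathcal E_\C^{\otimes k})$$
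and let $P_k$ be the projection onto the $k$th summand, whose vectors are said to have {\em length} $k$. The algebra $A$ acts on the left through $x_0$ and on the right through $x_k$. For $\xi \in \rL^2(X^2, \nu; \mathcal E_\C)$, put $\xi^\sharp(x, x') = \overline{\xi(x', x)}$. We call $\xi$ a {\em bounded vector} if $x \mapsto \int \|\xi(x, x')\|^2 \nu(x, \mathrm dx')$ and the analogous function for $\xi^\sharp$ are essentially bounded. A bounded vector defines bounded {\em creation operators}
\begin{align*}
(\ell(\xi)\eta)(x_0, \dots, x_{k+1}) &= \xi(x_0, x_1) \otimes \eta(x_1, \dots, x_{k+1}), \\
(r(\xi)\eta)(x_0, \dots, x_{k+1}) &= \eta(x_0, \dots, x_k) \otimes \xi(x_k, x_{k+1}).
\end{align*}
Their adjoints are the {\em annihilation operators}. The operator $\ell(\zeta)^*\ell(\xi)$ is the left action of an element of $A$, the $A$-valued inner product of $\zeta$ and $\xi$. Moreover, $\ell(\xi)$ commutes with the right action of $A$. The symmetric statements hold for $r$, and
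\begin{equation}\label{eq-commutators}
[\ell(\xi), r(\zeta)] = 0, \qquad [\ell(\xi)^*, r(\zeta)] = P_0 \, \ell(\xi)^* r(\zeta) P_0.
\end{equation}

Put $S(\xi) := \ell(\xi) + \ell(\xi^\sharp)^*$. Let $\Phi(\nu, \mathcal E)$ be the von Neumann algebra generated by the left action of $A$ and all the $S(\xi)$. The elements of the $\ast$-algebra with the same generators will be called {\em polynomials}. We use the following standard facts, whose case $m(X) = \infty$ follows from the finite case by exhausting $X$ with sets of finite measure.
\begin{itemize}
\item[(F1)] The projection $P_0$ implements a faithful normal conditional expectation $\rE_A$ onto $A$, and $\Tr = m \circ \rE_A$ is a trace. We have $\rL^2(\Phi(\nu, \mathcal E)) = \cH$, where $S(\xi)$ corresponds to $\xi$. Right multiplication by $S(\xi)$ is $r(\xi) + r(\xi^\sharp)^*$.
\item[(F2)] We have $\Phi(\nu, \mathcal E_1 \oplus \mathcal E_2) = \Phi(\nu, \mathcal E_1) \ast_A \Phi(\nu, \mathcal E_2)$. An orthogonal transformation $U$ of $\mathcal E$ induces a trace preserving automorphism that acts by $U^{\otimes k}$ on vectors of length $k$.
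\item[(F3)] Let $T$ be an automorphism of $X$ with $m(TE) = \lambda m(E)$ for all Borel sets $E$, and assume that $(T \times T)_\ast \nu' \sim \nu$. Then $a \mapsto a \circ T^{-1}$ extends to an isomorphism $\Theta : \Phi(\nu', \mathcal E) \to \Phi(\nu, \mathcal E)$ with $\Tr \circ \Theta = \lambda \Tr$.
\end{itemize}
For (F3), one transports bounded vectors by $T$ and multiplies them by the square root of the Radon--Nikodym derivative of the kernels. This respects $\sharp$ and the $A$-valued inner products.

\section{Structure of semicircular systems over abelian von Neumann algebras}\label{structure}

The results of this section hold for any symmetric kernel.

\begin{nota}\label{nota-general}
Put $\cM := \Phi(\nu, \ell^2_\R)$ and $\tM := \Phi(\nu, \ell^2_\R \oplus \ell^2_\R) = \cM_1 \ast_A \cM_2$, and identify $\cM$ with $\cM_1$. Let $\alpha \in \operatorname{Aut}(\tM)$ be induced by the rotation of angle $\pi/4$ and $\beta \in \operatorname{Aut}(\tM)$ by $1 \oplus (-1)$. Then $\beta$ is the identity on $\cM$, and we have $\beta\alpha = \alpha^{-1}\beta$ and $\alpha^2(\cM_1) = \cM_2$.
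\end{nota}

\subsection*{Normalizers}

The first half of the next proof is Popa's malleability argument \cite{Po03, Po06}.

\begin{prop}\label{prop-long}
Keep Notation \ref{nota-general}. Let $e \in \cM$ be any nonzero finite trace projection and $Q \subset e \cM e$ any von Neumann subalgebra with $Q \npreceq_\cM A$.
\begin{enumerate}
\item There is a sequence $(w_j)_j$ in $\mathcal U(Q)$ such that $\|P_k(a w_j b)\|_2 \to 0$ for all $k \geq 0$ and all $a, b \in \cM$.
\item We have $\alpha(Q) \npreceq_{\tM} \cM_i$ for $i = 1, 2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $w \in \mathcal U(Q)$, we have $\Tr(w \alpha(w)^*) = \sum_k 2^{-k/2} \|P_k w\|_2^2$. Suppose that these numbers are bounded below by some $\delta > 0$. The element of minimal $\|\cdot\|_2$-norm in the closed convex hull of $\{w\alpha(w)^* : w \in \mathcal U(Q)\}$ then has trace at least $\delta$. Its polar part is a nonzero partial isometry $v \in e \tM \alpha(e)$ such that $av = v\alpha(a)$ for all $a \in Q$. By Lemma \ref{lem-IPP}, $vv^* \in \cM$, so that $\beta(v)$ and $v$ have the same left support. Hence $v' := \alpha(\beta(v)^*v)$ is a nonzero partial isometry, and $a v' = v' \alpha^2(a)$ for all $a \in Q$. Thus $Q \preceq_{\tM} \cM_2$, contradicting Lemma \ref{lem-IPP}.

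We therefore find $w_j \in \mathcal U(Q)$ with $\|P_k w_j\|_2 \to 0$ for all $k$. Multiplication by a polynomial changes lengths by a bounded amount, so the conclusion holds when $a$ and $b$ are polynomials. The general case follows from Kaplansky's density theorem and the inequality
\begin{equation}\label{eq-approx}
\|a w_j b - a_0 w_j b_0\|_2 \leq \|(a - a_0)e\|_2 \|b\| + \|a_0\| \|e(b - b_0)\|_2.
\end{equation}

(2) Let $R_n$ be the projection of $\rL^2(\tM)$ onto the tensors having at most $n$ letters in the second copy of $\ell^2$. Then
$$\|R_n \alpha(w_j)\|_2^2 = \sum_{k \geq 0} \Big( 2^{-k} \sum_{i \leq n} \binom{k}{i} \Big) \|P_k w_j\|_2^2.$$
The coefficient in brackets tends to $0$ as $k \to \infty$, so $\|R_n \alpha(w_j)\|_2 \to 0$ for every $n$. Given polynomials $a, b \in \tM$, the vector $R_0(a \eta b)$ only depends on $R_n\eta$ for some fixed $n$. Since $R_0$ implements $\rE_{\cM_1}$, we get $\|\rE_{\cM_1}(a \alpha(w_j) b)\|_2 \to 0$. As in \eqref{eq-approx}, this extends to all $a, b \in \tM$. The case of $\cM_2$ is the same.
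\end{proof}

\begin{thm}\label{thm-normalizer}
Keep Notation \ref{nota-general}. Let $e \in \cM$ be any nonzero projection dominated by a finite trace projection of $A$, and $D \subset e \cM e$ any amenable von Neumann subalgebra. Assume that $\mathcal N_{e \cM e}(D)\dpr$ has a unital von Neumann subalgebra $Q$ with no amenable direct summand. Then $D \preceq_\cM A$.
\end{thm}

\begin{proof}
Since $A$ is abelian, $Q \npreceq_\cM A$. By Proposition \ref{prop-long}, $\alpha(Q) \npreceq_{\tM} \cM_i$ for $i = 1, 2$. The same then holds for the normalizer of $\alpha(D)$ in $\alpha(e) \tM \alpha(e)$, which contains $\alpha(Q)$. As $\alpha$ is the identity on $A$, Theorem \ref{thm-Vaes} applies to $\alpha(D)$ and gives $D \preceq_{\tM} A$. We conclude by Lemma \ref{lem-IPP}.
\end{proof}

\subsection*{A relative condition (AO)}

The use of a nuclear Toeplitz algebra to check condition (AO) on a Fock space is well known (see e.g.\ \cite{Sh03}). We need the following version relative to $A$.

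\begin{thm}\label{thm-AO}
Keep Notation \ref{nota-general}. Let $e \in \cM$ be any finite trace projection and $(y_n)_n$ any bounded sequence in $e \cM e$ such that $\lim_{n \to \omega} \|\rE_A(a y_n b)\|_2 = 0$ for all $a, b \in \cM$. Then the functional
$$\cM \odot \cM\op \to \C : a \otimes b\op \mapsto \lim_{n \to \omega} \Tr(y_n^* a y_n b)$$
is min-continuous.
\end{thm}

\begin{proof}
For $n \geq 0$, let $\cS_n$ be the linear span of the operators $RP_0W$, where $R \in \mathbf B(\rL^2(A))$ and $W$ is a product of at most $n$ annihilation operators. Put $\cS_{-1} = \{0\}$. By \eqref{eq-commutators}, left and right annihilation operators commute.

\begin{claim}
The space $\cS_n$ is stable under right multiplication by both actions of $A$, and $\cS_n C \subset \cS_{n-1}$ for every creation operator $C$.
\end{claim}

\begin{proof}[Proof of the Claim]
By symmetry, it suffices to treat the left action of $a \in A$ and $C = \ell(\xi)$. If $W$ contains a left annihilation operator, write $W = W' \ell(\zeta)^*$. Then $Wa = W'\ell(a^*\zeta)^*$. Otherwise $a$ commutes with $P_0W$. This proves the first assertion.

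If $W = W'\ell(\zeta)^*$, the second assertion follows from the first because $\ell(\zeta)^*\ell(\xi) \in A$. If $W = 1$, then $P_0 W \ell(\xi) = 0$. In the remaining case, $W = r(\zeta)^* W'$ where $W'$ is a product of right annihilation operators. Since these commute with $\ell(\xi)$ on vectors of positive length, we have $P_0 W \ell(\xi) = (P_0 r(\zeta)^* \ell(\xi) P_0) P_0 W'$.
\end{proof}

Let $\mathbf B(\cH)$ act diagonally on the ultrapower Hilbert space $\cH_\omega$. Denote by $\mathcal K \subset \cH_\omega$ the common kernel of all the $\cS_n$. We show by induction on $n$ that $\cS_n$ annihilates $y := (y_k)_\omega$. Let $W$ be a product of $n$ annihilation operators. Replace in $W$ each $\ell(\xi)^*$ by $\ell(\xi)^* + \ell(\xi^\sharp)$ and each $r(\xi)^*$ by $r(\xi)^* + r(\xi^\sharp)$. The resulting operator $\widehat W$ is of the form $\eta \mapsto a \eta b$ with $a, b \in \cM$, so $P_0 \widehat W y = 0$ by assumption. By the Claim, $P_0 \widehat W - P_0 W \in \cS_{n-1}$. Hence $P_0 W y = 0$, and we conclude that $y \in \mathcal K$.

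Let $\mathcal T_\ell$ be the C$^*$-algebra generated by the left action of $A$ and the $\ell(\xi)$, and define $\mathcal T_r$ in the same way. As a quotient of a Toeplitz--Pimsner algebra over the abelian C$^*$-algebra $A$, the algebra $\mathcal T_\ell$ is nuclear \cite[Theorem 4.6.25]{BO08}. By the Claim, $\mathcal K$ is invariant under $\mathcal T_\ell$ and $\mathcal T_r$. By \eqref{eq-commutators}, their restrictions to $\mathcal K$ commute. The representation of $\mathcal T_\ell \odot \mathcal T_r$ on $\mathcal K$ is therefore min-continuous.

Let $\mathfrak A \subset \mathcal T_\ell$ be the norm closure of the polynomials, an exact C$^*$-algebra that is weakly dense in $\cM$. Let $\mathcal K_0$ be the closed linear span of $\cM y \cM$. We have $\|a y b\| \leq \|ae\|_2 \|b\| \sup_k \|y_k\|$ and a symmetric inequality on the right, so both actions of $\cM$ on $\mathcal K_0$ are normal. In particular, $\mathfrak A y \mathfrak A$ is total in $\mathcal K_0$ and $\mathcal K_0 \subset \mathcal K$. The representation of $\cM \odot \cM\op$ on $\mathcal K_0$ is thus normal in each variable and min-continuous on $\mathfrak A \odot \mathfrak A\op$. When $\mathfrak A$ is exact, any such representation is min-continuous on $\cM \odot \cM\op$ \cite[Lemma 9.2.9 and Theorem 9.3.1]{BO08}.
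\end{proof}

\section{A family of symmetric kernels}\label{kernels}

Let $K = \{\pm 1\}^\N$, a compact group with Haar probability measure $\mathrm dg$. For $b \in [0, 1/2]^\N$, let $\mu(b)$ be the product measure on $K$ whose $n$th coordinate has mean $b_n$. Then $\mu(b) \ast \mu(b') = \mu(bb')$. By Kakutani's theorem \cite{Ka48}, $\mu(b)$ is equivalent to the Haar measure when $b \in \ell^2$. For a real sequence $z$, put
$$L_1(z) := \lim_N \frac1N \sum_{n \leq N} z_n \quad \text{and} \quad L_2(z) := \lim_N \frac{1}{\log N} \sum_{n \leq N} \frac{z_n}{\sqrt n}$$
whenever these limits exist. Kolmogorov's convergence criterion and Kronecker's lemma show that if $L_i(b)$ exists, then
\begin{equation}\label{eq-LLN}
L_i(z) = L_i(b) \quad \text{for } \mu(b)\text{-almost every } z \in K.
\end{equation}

\begin{nota}\label{nota-kernel}
Let $X = \R \times K$ and $m = e^s \rd s \rd g$. We write $x = (s, g)$, $x' = (s', g')$ and $z = gg'$. Put $h(g) := \sum_n 2^{-n-1}(1 + g_n)$. The map $h : K \to [0,1]$ is continuous, is injective off a countable set and sends the Haar measure to the Lebesgue measure. For $c \geq 0$, consider the open set
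$$V_c := \{(x, x') \in X^2 : |s - s'| < c + h(g) + h(g')\}.$$
Fix a homeomorphism $\varphi : \R \to (1/4, 1/2)$. Define the sequences $b^\ast := (1/2)_n$ and $b^v := (\varphi(v) n^{-1/2})_n$ for $v \in \R$. Given a Borel probability measure $\kappa$ on $\R$, put
\begin{equation}\label{eq-pi}
\pi_{s, s'} := \mu(b^\ast) + \int_\R \mu\big(b^{u + (s + s')/2}\big) \rd \kappa(u).
\end{equation}
In the coordinates $(s, s', g, z)$, define a symmetric kernel by
$$\nu = \nu^\kappa := 1_{V_0} \, e^{s + s'} \rd s \rd s' \rd g \; \pi_{s, s'}(\mathrm dz).$$
We write $\nu = \nu^{\rm rig} + \nu^{\rm cod}$ according to the two terms of \eqref{eq-pi}, and speak of the {\em rigid} and the {\em coding} part. Finally, put $\cM_\kappa := \Phi(\nu^\kappa, \ell^2_\R)$ and $M_\kappa := p \cM_\kappa p$, where $p = 1_{[0, \log 2] \times K} \in A$ has trace $1$.
\end{nota}

\subsection*{Decay of correlations}

\begin{lem}\label{lem-mixing}
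Keep Notation \ref{nota-kernel}. Let $(a_j)_j$ and $(c_j)_j$ be any sequences in the unit ball of $A$ with $a_j \to 0$ $\sigma$-weakly. Then for all $\xi, \eta \in \rL^2(\cM_\kappa)$,
$$\limsup_j |\langle a_j \xi c_j, \eta \rangle| \leq \sum_{k \geq 0} 2^{-k} \|P_k \xi\|_2 \|P_k \eta\|_2.$$
\end{lem}

\begin{proof}
It suffices to show that for $k \geq 1$ and $f \in \rL^1(\nu_k)$,
\begin{equation}\label{eq-mixing}
\limsup_j \Big| \int a_j(x_0) c_j(x_k) f \rd \nu_k \Big| \leq 2^{-k} \|f\|_1.
\end{equation}
We describe $\nu_k$ by means of auxiliary variables. Let $\theta = (s_0, \dots, s_k, u_1, \dots, u_k)$ range over $\R^{k+1} \times (\R \sqcup \{\ast\})^k$, endowed with the product of the measures $e^{s_i} \rd s_i$ and $\kappa + \delta_\ast$. Given $\theta$, choose $g_0, z_1, \dots, z_k \in K$ independently. Here $g_0$ is Haar distributed, and $z_i$ has law $\mu(b^\ast)$ if $u_i = \ast$ and law $\mu(b^{u_i + (s_{i-1} + s_i)/2})$ otherwise. Put $g_i = g_{i-1}z_i$ and $x_i = (s_i, g_i)$. Then $\nu_k$ is the image of the restriction of this measure to the set where all the pairs $(x_{i-1}, x_i)$ lie in $V_0$. So it is enough to prove \eqref{eq-mixing} for integrable functions on this larger space.

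By density, we may assume that $f = 1_{I \times C}$. Here $I$ is a set of parameters $\theta$ of finite measure, and $C$ prescribes the first $n$ coordinates of $g_0, z_1, \dots, z_k$. Let $a'_j(s)$ be the average of $a_j(s, \cdot)$ over the cylinder that $C$ prescribes for $g_0$. Define $c'_j(s)$ likewise, using $g_k$. Conditionally on $\theta$ and $C$, the remaining coordinates of $g_0$ are Haar distributed. Those of $g_k$ are obtained by multiplying them with independent signs whose means lie in $[0, 2^{-k}]$. The corresponding convolution operator has norm at most $2^{-k}$ on functions of mean zero. Hence
$$\big| \mathbf E[a_j(x_0) c_j(x_k) \mid \theta, C] - a'_j(s_0) c'_j(s_k) \big| \leq 2^{-k}.$$
It remains to see that $\int_I a'_j(s_0) c'_j(s_k) \mathbf P(C \mid \theta) \rd \theta \to 0$. Since $a'_j \to 0$ $\sigma$-weakly, this follows by integrating first in $s_0$ and using dominated convergence.
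\end{proof}

\begin{lem}\label{lem-control}
Keep Notation \ref{nota-kernel}. Let $D$ be any diffuse von Neumann algebra and $\psi, \psi' : D \to \bM_n(A)$ any normal $\ast$-homomorphisms such that $\psi(1)$ has finite trace. If $y \in \psi(1)\bM_n(\cM_\kappa)$ satisfies $\psi(d) y = y \psi'(d)$ for all $d \in D$, then $y \in \bM_n(A)$. In particular, $A$ is maximal abelian in $\cM_\kappa$.
\end{lem}

\begin{proof}
Choose $d \in \mathcal U(D)$ with $d^j \to 0$ $\sigma$-weakly. After conjugating $\psi$ and $\psi'$ by unitaries of $\bM_n(A)$, we may assume that the normal elements $\psi(d)$ and $\psi'(d^*)$ are diagonal. We have $y = \psi(d)^j y \psi'(d^*)^j$ for all $j \geq 1$. Thus every entry $\xi \in \rL^2(\cM_\kappa)$ of $y$ satisfies $\xi = a_j \xi c_j$, for sequences as in Lemma \ref{lem-mixing}. The same holds for $P_k\xi$, whence $\|P_k \xi\|_2^2 \leq 2^{-k} \|P_k \xi\|_2^2$. So $P_k \xi = 0$ for all $k \geq 1$. For the last assertion, take $D = Aq$ with $q \in A$ of finite trace.
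\end{proof}

For the coordinate functions, the rigid part of $\nu$ attains the bound of Lemma \ref{lem-mixing}. This has the following consequence.

\begin{lem}\label{lem-nonAO}
Keep Notation \ref{nota-kernel}. Let $q \in A$ be any nonzero finite trace projection and define $u_n \in \mathcal U(Aq)$ by $u_n(s, g) = q(s, g) g_n$. Then $u_n \to 0$ $\sigma$-weakly, and the functional $a \otimes b\op \mapsto \lim_{n \to \omega} \Tr(u_n a u_n b)$ on $q\cM_\kappa q \odot (q\cM_\kappa q)\op$ is not min-continuous.
\end{lem}

\begin{proof}
The first assertion is clear. By the martingale convergence theorem, there is a product $Z$ of a dyadic interval and a cylinder such that $Z \times Z \subset V_0$ and such that $E := Z \cap \{q = 1\}$ has relative measure larger than $2/3$ in $Z$ for $\mathrm ds \rd g$. On $Z \times Z$, the measure $\nu^{\rm rig}$ is equivalent to $\mathrm ds \rd s' \rd g \, \mu(b^\ast)(\mathrm dz)$, both of whose marginals are proportional to $\mathrm ds \rd g$. Hence $\delta := \nu^{\rm rig}(E \times E) > 0$.

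By \eqref{eq-LLN}, $\nu^{\rm rig}$ is the restriction of $\nu$ to $\{L_1(z) = 1/2\}$. Let $\xi$ be the indicator function of $(E \times E) \cap \{L_1(z) = 1/2\}$, and let $(e_i)_i$ be an orthonormal basis of $\ell^2_\R$. Put $\ell_i := \ell(\xi e_i)$ and $S_i := \ell_i + \ell_i^* \in q \cM_\kappa q$. Under $\mu(b^\ast)$, the coordinates $z_n$ converge $\sigma$-weakly to $1/2$. Therefore, for every $i$,
$$\Tr(u_n S_i u_n S_i) = \int_{E \times E} z_n \rd \nu^{\rm rig} \to \delta/2.$$
The functional thus takes the value $d \delta/2$ on $\sum_{i \leq d} S_i \otimes S_i\op$. On the other hand, the $\ell_i$ have orthogonal ranges, so that
$$\Big\| \sum_{i \leq d} S_i \otimes S_i\op \Big\|_{\min} \leq 2 \Big\| \sum_{i \leq d} \ell_i \otimes S_i\op \Big\|_{\min} \leq 4 \|\ell_1\|^2 \sqrt d.$$
Letting $d \to \infty$ proves the lemma.
\end{proof}

\subsection*{Recovering the measure $\kappa$}

\begin{lem}\label{lem-classes}
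Keep Notation \ref{nota-kernel}.
\begin{enumerate}
\item The measure $\nu$ is singular to $\nu^{(k)}$ for all $k \geq 2$.
\item The part of $\nu^{(2)}$ that is absolutely continuous with respect to $m \otimes m$ is equivalent to $(m \otimes m)|_{V_2}$.
\item We have $\nu^\kappa \sim \nu^{\kappa'}$ if and only if $\kappa \sim \kappa'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq-LLN}, $\nu$ is carried by the set where either $L_1(z) = 1/2$, or $L_1(z) = 0$ and $1/4 < L_2(z) < 1/2$. Along a path with $k \geq 2$ steps, the law of $z = g_0g_k$ is absolutely continuous with respect to a mixture of measures $\mu(b)$, where $b$ is a product of $k$ sequences $b^\ast$ or $b^v$. If all steps are rigid, then $L_1(z) = 2^{-k}$. If exactly one step is coding, then $L_1(z) = 0$ and $0 < L_2(z) < 1/4$. Otherwise $L_1(z) = L_2(z) = 0$.

(2) The measure $m \otimes m$ is carried by $\{L_1(z) = L_2(z) = 0\}$. So only the paths with two coding steps can contribute to the absolutely continuous part. Their contribution is indeed absolutely continuous, since $b^v b^{v'} \in \ell^2$, and it is carried by $V_2$.

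Conversely, let $(x, x') \in V_2$. Taking $g''$ with $h(g'') = 1$, we find $x''$ such that $(x, x'')$ and $(x'', x')$ lie in $V_0$. Choose neighbourhoods $Z, Z'', Z'$ of these points, each the product of an interval and a cylinder of a common depth $n$, with $Z \times Z'' \subset V_0$ and $Z'' \times Z' \subset V_0$. Fix real coordinates in the three intervals and the parameters $u_1, u_2 \in \R$ of the two steps. The path visits the three cylinders with positive probability. Conditionally on this event, the coordinates of $(g, g')$ beyond $n$ have a law equivalent to the Haar measure, by Kakutani's theorem. Thus $(m \otimes m)|_{Z \times Z'} \ll \nu^{(2)}$.

(3) If $\kappa \sim \kappa'$, then $\nu^\kappa$ and $\nu^{\kappa'}$ have the same null sets. For the converse, note that $\nu^{\rm cod}$ is the restriction of $\nu$ to $\{L_1(z) = 0\}$. By \eqref{eq-LLN}, the Borel function $\varphi^{-1}(L_2(z)) - (s + s')/2$ sends the class of $\nu^{\rm cod}$ to the class of $\kappa$. This function does not depend on $\kappa$.
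\end{proof}

\begin{prop}\label{prop-translation}
Keep Notation \ref{nota-kernel} and let $t \in \R$. The following conditions are equivalent.
\begin{itemize}
\item[(i)] There is an automorphism $T$ of $X$ such that $m(TE) = e^t m(E)$ for all Borel sets $E$ and $(T \times T)_\ast \nu^{\kappa'} \sim \nu^\kappa$.
\item[(ii)] We have $\kappa' \sim \kappa \ast \delta_t$.
\end{itemize}
Moreover, any $T$ as in {\rm (i)} is almost everywhere equal to $T_t : (s, g) \mapsto (s + t, g)$.
\end{prop}

\begin{proof}
Let $T$ be as in (i). Then $T \times T$ sends $(\nu^{\kappa'})^{(2)}$ to $(\nu^\kappa)^{(2)}$. By Lemma \ref{lem-classes} (2), it preserves $V_2$ up to $m \otimes m$-null sets. Write $V_c(x) = \{x' : (x, x') \in V_c\}$. Since
$$V_6 = \{(x, x') : m(V_2(x) \cap V_2(x')) > 0\},$$
the set $V_6$ is preserved as well. Hence $m(V_c(Tx)) = e^t m(V_c(x))$ for $c = 2, 6$ and almost every $x$. Direct integration gives
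\begin{equation}\label{eq-degree}
m(V_c(s, g)) = 4 \sinh(1/2) \, e^s \sinh(c + 1/2 + h(g)).
\end{equation}
The ratio of the values for $c = 6$ and $c = 2$ equals $\cosh 4 + \sinh 4 \coth(5/2 + h(g))$, which is an injective function of $h(g)$. So $T$ preserves the coordinate $g$, and then \eqref{eq-degree} shows that $T = T_t$.

By \eqref{eq-pi}, $(T_t \times T_t)_\ast \nu^{\kappa'}$ is a scalar multiple of $\nu^{\kappa' \ast \delta_{-t}}$. The equivalence of (i) and (ii) now follows from Lemma \ref{lem-classes} (3).
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

Keep Notation \ref{nota-kernel}. By Lemma \ref{lem-control}, any central element $a \in \cM_\kappa$ lies in $A$. As it commutes with all the $S(\xi)$, we have $a(x) = a(x')$ almost everywhere for $\nu$, and hence for $\nu^{(2)}$. By Lemma \ref{lem-classes} (2), $a$ is constant. Since the trace is infinite, and is semifinite on the diffuse algebra $A$, we see that $\cM_\kappa$ is a ${\rm II_\infty}$ factor and $M_\kappa$ is a ${\rm II_1}$ factor. By Lemma \ref{lem-nonAO} with $q = p$, the representation of $M_\kappa \odot M_\kappa\op$ on $\rL^2(M_\kappa)$ is not min-continuous. So $M_\kappa$ is not amenable \cite{Co75}.

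\subsection*{Proof of item (1)}

{\bf Strong solidity.} Let $D \subset M_\kappa$ be a diffuse amenable subalgebra and suppose that $Q := \mathcal N_{M_\kappa}(D)\dpr$ is not amenable. Choose a nonzero projection $e \in \mathcal Z(Q)$ such that $Qe$ has no amenable direct summand. By Theorem \ref{thm-normalizer}, $De \preceq_{\cM_\kappa} A$. We obtain a normal $\ast$-homomorphism $\psi : D \to \bM_n(A)$ with $\psi(1)$ of finite trace and a nonzero partial isometry $v \in \bM_{1,n}(e \cM_\kappa)\psi(1)$ such that $dv = v\psi(d)$ for all $d \in D$.

For $u \in \mathcal N_{M_\kappa}(D)$, the element $y = v^*uv$ satisfies $\psi(d) y = y \psi(u^*du)$ for all $d \in D$. By Lemma \ref{lem-control}, $y \in \bM_n(A)$. Hence $v^*Qv \subset \bM_n(A)$. Since $vv^* \in D' \cap M_\kappa \subset Q$ and $vv^* \leq e$, the algebra $Qe$ has a nonzero corner of type ${\rm I}$. This is a contradiction.

{\bf Approximation properties.} The Haagerup property and the CMAP hold for $\rL(\F_\infty)$. Among tracial von Neumann algebras, they pass to subalgebras, corners and weak closures of increasing unions. Define $\widehat\nu$ like $\nu$, with $V_0$ replaced by the larger set $\{|s - s'| < 2\}$. Then $\cM_\kappa$ is a subalgebra of $\mathcal P := \Phi(\widehat\nu, \ell^2_\R)$, and it suffices to treat $p \mathcal P p$.

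Put $A_n := \rL^\infty([-n, n] \times \{\pm1\}^n) \subset A$. Let $\mathcal D_n$ be the space of bounded Borel $\ell^2$-valued functions $\xi(s, s', g, z)$ that vanish unless $|s|, |s'| \leq n$ and that depend on $g$ only through $g_1, \dots, g_n$. It is an $A_n$-bimodule and it is stable under $\sharp$. As $\pi_{s,s'}$ does not depend on $g$, the $A$-valued inner products of elements of $\mathcal D_n$ lie in $A_n$. So the finite von Neumann algebra $\mathcal P_n$ generated by $A_n$ and $S(\mathcal D_n)$ is the $A_n$-valued semicircular system \cite{Sh97} of the bimodule $\mathcal L_n := \overline{\mathcal D_n}$ with its involution $\sharp$. The algebras $\mathcal P_n$ increase and their union is dense in $\rL^2(\mathcal P)$. Hence $\bigcup_n p \mathcal P_n p$ is weakly dense in $p \mathcal P p$.

The distribution of $(s, s')$ under $\widehat\nu$ is absolutely continuous. So there is a bimodular isometry $U$ of $\mathcal L_n$ into the countable multiple $\mathcal C$ of the coarse $A_n$-bimodule. Denote by $\sharp$ also the canonical involution of $\mathcal C$, and put $U'\xi = (U\xi^\sharp)^\sharp$. Then
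$$\xi \mapsto \Big( \frac{U\xi + U'\xi}{2}, \frac{U\xi - U'\xi}{2 \mathrm i} \Big)$$
is a bimodular isometry into $\mathcal C \oplus \mathcal C \cong \mathcal C$ that commutes with $\sharp$. Thus $\mathcal P_n$ embeds into the semicircular system of $\mathcal C$, which is $A_n \ast \rL(\F_\infty) \cong \rL(\F_\infty)$. This proves item (1).

\subsection*{Proof of item (2)}

We have $M_{\kappa'} \cong (M_\kappa)^{\exp(t)}$ if and only if there is an isomorphism $\Theta : \cM_{\kappa'} \to \cM_\kappa$ with $\Tr \circ \Theta = e^t \Tr$. If $\kappa' \sim \kappa \ast \delta_t$, such an isomorphism exists by Proposition \ref{prop-translation} and (F3). Conversely, assume that $\Theta$ is given. Put $\cM := \cM_\kappa$ and $B := \Theta(A)$.

{\bf Step 1.} {\em For every nonzero finite trace projection $e \in B$, we have $Be \preceq_\cM A$.}

Apply Lemma \ref{lem-nonAO} in $\cM_{\kappa'}$ to $q = \Theta^{-1}(e)$, and put $y_n := \Theta(u_n) \in Be$. The conclusion of Theorem \ref{thm-AO} fails for $(y_n)_n$. So there are $a, b$ in the unit ball of $\cM$ such that $a_n := \rE_A(a y_n b)$ satisfies $\lim_{n \to \omega} \|a_n\|_2 > 0$. The sequence $(a_n)_n$ lies in the unit ball of $A$, is bounded for $\|\cdot\|_2$ and tends to $0$ $\sigma$-weakly. In the ultrapower of $\rL^2(\cM)$, consider the vectors $y := (y_n)_\omega$ and $\zeta := (a_n)_\omega$. Since $Be$ is abelian, for every $w \in \mathcal U(Be)$ we have
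\begin{equation}\label{eq-constant}
\langle y, w a^* \zeta b^* w^* \rangle = \langle y, a^* \zeta b^* \rangle = \|\zeta\|^2 > 0.
\end{equation}

Suppose that $Be \npreceq_\cM A$, and take $w_j \in \mathcal U(Be)$ as in Proposition \ref{prop-long} (1). For all $c, d \in \cM$, Lemma \ref{lem-mixing} gives
\begin{align*}
|\langle w_j a^* \zeta b^* w_j^*, c \zeta d \rangle| &= \lim_{n \to \omega} |\langle a_n^* (c^* w_j a^*) a_n, d w_j b \rangle| \\
&\leq \|d\| \, \|e\|_2 \sum_{k \geq 0} 2^{-k} \|P_k(c^* w_j a^*)\|_2,
\end{align*}
and the right-hand side tends to $0$ as $j \to \infty$. The vectors $w_j a^* \zeta b^* w_j^*$ form a bounded sequence in the closed linear span of $\cM \zeta \cM$. They therefore tend to $0$ weakly, contradicting \eqref{eq-constant}.

{\bf Step 2.} {\em There exists $u \in \mathcal U(\cM)$ such that $u^* B u = A$.}

Call a partial isometry $v \in \cM$ a {\em link} if $vv^* \in B$ has finite trace, $v^*v \in A$ and $v^*Bv = Av^*v$. Let $e \in B$ be a nonzero finite trace projection. Step 1 yields a projection $e_0 \in Be$, a finite trace projection $f \in A$, a unital normal $\ast$-homomorphism $\psi : Be_0 \to Af$ and a nonzero partial isometry $v \in e_0 \cM f$ with $bv = v\psi(b)$ for all $b \in Be_0$. Then $vv^* \in B$ because $B$ is maximal abelian, and $v^*v \in A$ by Lemma \ref{lem-control}. The subalgebra $v^*Bv \subset Av^*v$ is maximal abelian in $v^*v \cM v^*v$, so $v$ is a link. Thus every nonzero projection of $B$ dominates the left support of a nonzero link. The same argument for $\Theta^{-1}$ shows that every nonzero projection of $A$ dominates the right support of a nonzero link.

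Let $v_1, v_2$ be links. The element $v_1^*v_2$ intertwines the homomorphisms $b \mapsto v_i^* b v_i$ from $B$ to $A$, so $v_1^*v_2 \in A$ by Lemma \ref{lem-control}. Symmetrically, $v_1v_2^* \in B$. An element of an abelian von Neumann algebra whose left and right supports are orthogonal is zero. Hence $v_1$ and $v_2$ have orthogonal left supports if and only if they have orthogonal right supports. Take a maximal family of nonzero links with pairwise orthogonal supports. By the previous paragraph, both the left and the right supports add up to $1$. The sum of the family is the required unitary.

{\bf Step 3.} {\em We have $\kappa' \sim \kappa \ast \delta_t$.}

By Step 2, we may assume that $\Theta(A) = A$. Write $\Theta(a) = a \circ T^{-1}$ for $a \in A$, where $T$ is an automorphism of $X$ that multiplies $m$ by $e^t$. The $A$-bimodule $\mathcal L := \rL^2(\cM_\kappa) \ominus \rL^2(A)$ has spectral measure class $\sum_{k \geq 1} \nu^{(k)}$ on $X^2$, and $\mathcal L \otimes_A \mathcal L$ has spectral measure class $\sum_{k \geq 2} \nu^{(k)}$. By Lemma \ref{lem-classes} (1), the class of $\nu^\kappa$ is the part of the former that is singular to the latter. The same description holds for $\kappa'$, so $(T \times T)_\ast \nu^{\kappa'} \sim \nu^\kappa$. Proposition \ref{prop-translation} gives $\kappa' \sim \kappa \ast \delta_t$, and the Main Theorem is proved. \qed

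\section{Further results}\label{further}

We saw that $M_\kappa$ sits in the weak closure of an increasing union of algebras that embed into $\rL(\F_\infty)$. The factor itself admits no such embedding.

\begin{prop}
For every $\kappa$, the factor $M_\kappa$ does not embed into $\rL(\F_\infty)$.
\end{prop}

\begin{proof}
We have $\rL(\F_\infty) = \Phi(\nu, \ell^2_\R)$ when $X$ is a point, and $\rE_A$ is then the trace. So Theorem \ref{thm-AO} applies to every bounded sequence in $\rL(\F_\infty)$ that tends to $0$ $\sigma$-weakly. An embedding of $M_\kappa$ would contradict Lemma \ref{lem-nonAO} for $q = p$.
\end{proof}

\begin{prop}
For every $\kappa$, there is a continuum of pairwise not stably isomorphic strongly solid ${\rm II_1}$ factors with the Haagerup property, the CMAP and fundamental group $\exp(H_\kappa)$.
\end{prop}

\begin{proof}
For $c \in [1/4, 1/2)$, repeat the construction with a homeomorphism $\varphi_c : \R \to (c, 1/2)$ in place of $\varphi$. The proofs only use that $\varphi$ is continuous and injective with values in $(1/4, 1/2)$, so each resulting factor has the stated properties. Suppose that the factors obtained from $c$ and $c'$ are stably isomorphic. Steps 1--3 and the first paragraph of the proof of Proposition \ref{prop-translation} show that some $T_t$ matches the classes of the two kernels. The function $L_2(z)$ is invariant under $T_t \times T_t$, and its distribution under the coding part has support $[c, 1/2]$. Hence $c = c'$.
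\end{proof}

\begin{rem}\label{rem-open}
We do not know whether the fundamental group of every ${\rm II_1}$ factor with separable predual is also that of a strongly solid one. In particular, we have not treated the whole class $\mathcal S_{\rm centr}$ of \cite{PV08b}.
\end{rem}

\end{document}
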